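\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\tri}{\triangle}
\newcommand{\as}{\underline{S}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}

\title[Long time existence of the pseudo-Calabi flow]{Long time existence and convergence of the pseudo-Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first show that the pseudo-Calabi flow exists for all time on every compact K\"ahler manifold and from every initial metric. Then we show that it converges exponentially to a cscK metric whenever the K\"ahler class contains one. This proves a conjecture and answers a question stated by Chen and Zheng. Finally, we start the flow from an arbitrary potential of finite energy, in particular from a $C^{1,1}$ potential. The main new tool is an estimate for the linearized complex Monge-Amp\`ere operator which needs only a two-sided bound on the volume form.
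\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One would like to find constant scalar curvature K\"ahler (cscK) metrics by a geometric flow which can be started anywhere in the K\"ahler class. In the canonical class the K\"ahler-Ricci flow does not develop singularities in finite time, by Cao's theorem \cite{Cao}. For a general class, Chen and Zheng \cite{CZ} studied the pseudo-Calabi flow
\begin{equation}\label{intro: flow}
\left\{
\begin{aligned}
\frac{\p\vphi}{\p t}&=-f(\vphi),\\
\tri_\vphi f(\vphi)&=S(\vphi)-\as,
\end{aligned}
\right.
\end{equation}
which reduces to the K\"ahler-Ricci flow in the canonical class. They proved short time existence for $C^{2,\alpha}$ initial potentials, extension under a bound on the Ricci curvature, and stability near a cscK metric. We remove the restriction from each of these three theorems.

Our first result is Conjecture 8.3 of \cite{CZ}, which is attributed there to Chen.

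\begin{thm}\label{intro: long time}
On a compact K\"ahler manifold, the pseudo-Calabi flow from any smooth K\"ahler metric exists and is smooth for all $t\geq0$.
\end{thm}

The second one answers Question 8.5 of \cite{CZ}.

\begin{thm}\label{intro: convergence}
Suppose that the K\"ahler class contains a cscK metric, or that its $K$-energy is proper modulo automorphisms. Then the pseudo-Calabi flow from any metric in the class converges in $C^\infty$, exponentially fast, to a cscK metric.
\end{thm}

The two hypotheses are equivalent by Berman-Darvas-Lu \cite{BDL} and Chen-Cheng \cite{CC}. We do not use the theorem of Chen-Cheng, so we obtain a proof of it by a flow.

Our estimates depend on the initial potential only through its energy. This allows us to start from any point of the finite energy space $(\mathcal E^1,d_1)$, and answers Question 8.2 of \cite{CZ}.

\begin{thm}\label{intro: weak}
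For every $\vphi_0\in\mathcal E^1$ there is a smooth solution of the pseudo-Calabi flow on $M\times(0,\infty)$ with $d_1(\vphi(t),\vphi_0)\to0$ as $t\to0$. If $\vphi_0\in C^{1,1}$, the solution can be chosen so that $\vphi(t)\to\vphi_0$ uniformly.
\end{thm}

\noindent{\bf Remark.} The closest earlier works are two recent papers. Cheng and Tian \cite{CT} proved smoothing and stability for initial data whose volume form is $C^0$ close to a smooth one, respectively to a cscK one. They also proved convergence in classes near that of a K\"ahler-Einstein metric with discrete automorphism group, for initial volume forms with a given bound. They obtain all higher estimates from a bound on the volume form together with a continuity condition on the nonlocal term $P$ in \eqref{notations: PCF}. They point out that the obstacle in general is the lack of a complex version of the H\"older estimate of Caffarelli-Guti\'errez \cite{CG}. Tian and Zheng \cite{TZ} then proved Theorems \ref{intro: long time} and \ref{intro: convergence} for torus invariant metrics on toric manifolds, where convexity is available. For Rubinstein's time discretization \cite{Ru} of the flow, convergence modulo automorphisms is due to Zhang \cite{Zh}. The Calabi flow behaves differently: the preprint \cite{OA} constructs a finite time singularity on $\mathbb{CP}^{10}$.

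\medskip
The proof has three steps.
\begin{itemize}
\item We bound the volume form and $P$ in terms of the initial energy (Sections \ref{energy} and \ref{volume}). The comparison with an auxiliary Monge-Amp\`ere equation comes from Chen-Cheng \cite{CC}, and we use it in the manner of Guo-Phong-Tong \cite{GPT} and Guo-Phong-Sturm \cite{GPS}. The test functions are modelled on those for the weak K\"ahler-Ricci flow \cite{ST,GZ}.
\item We show that $|\nabla P|^2$ satisfies a uniform Kato condition as soon as the volume form is bounded above and below (Section \ref{linear}). This replaces the missing H\"older estimate and is the main point of the paper. At each scale we compare the metric with one whose Ricci curvature is bounded below. The latter is given by the equation of the Ricci iteration \cite{Ru}, or of the continuity method of La Nave-Tian \cite{LT}.
\item We use the Kato condition to bound the volume ratio in $W^{1,p}$ and conclude by a theorem of Chen-He \cite{CH} (Section \ref{long time}). This route to higher regularity is that of \cite{CT}. The passage from the estimates to convergence (Section \ref{space}) follows \cite{TZ}.
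\end{itemize}

\section{Notations and setup}\label{notations}

Let $(M,\om)$ be a compact connected K\"ahler manifold of dimension $n$, let $V=\int_M\om^n$, and let
\[
\HH=\{\vphi\in C^\infty(M,\mathbb R)\mid\om_\vphi=\om+\ddb\vphi>0\}.
\]
For $\vphi\in\HH$ we put $\mu_\vphi=V^{-1}\om_\vphi^n$ and $F=F_\vphi=\log(\om_\vphi^n/\om^n)$. For a K\"ahler metric $h$ we write
\[
\tri_hu=\tr_h\ddb u,\qquad\langle\nabla u,\nabla v\rangle_h=\mathrm{Re}\,h^{i\bar j}u_iv_{\bar j}.
\]
Lengths are measured with the multiple of the Riemannian metric whose Laplace-Beltrami operator is $\tri_h$. A subscript $\vphi$ stands for $\om_\vphi$. We fix $\kappa\geq1$ with $-\kappa\om\leq\Ric(\om)\leq\kappa\om$. All constants may depend on $(M,\om)$.

After a function of time is added to $\vphi$, the flow \eqref{intro: flow} becomes
\begin{equation}\label{notations: PCF}
\p_t\vphi=F-P,\qquad\tri_\vphi P=\tr_\vphi\Ric(\om)-\as,\qquad\int_MP\,d\mu_\vphi=0.
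\end{equation}
The last two equations define $P$ for every $\vphi\in\HH$. We shall often use
\begin{equation}\label{notations: basic}
\tri_\vphi\vphi=n-\tr_\vphi\om,\qquad|\tri_\vphi P|\leq\kappa\tr_\vphi\om+|\as|,\qquad\tr_\vphi\om\geq ne^{-F/n},
\end{equation}
and, along the flow,
\begin{equation}\label{notations: F}
(\p_t-\tri_\vphi)F=-\tri_\vphi P.
\end{equation}

We use freely the theorems of Yau \cite{Yau} and Aubin \cite{Au} on the solvability of $\om_\psi^n=e^{c\psi+u}\om^n$ for $c\geq0$ and smooth $u$ (with $\int e^u\om^n=V$ if $c=0$). The solutions depend smoothly on $u$, up to a constant if $c=0$. We also need the following results.

\begin{thm}[Chen-Zheng \cite{CZ}; see also {\cite[Theorem 1.2]{CT}}]\label{notations: CZ}
For each $\vphi_0\in\HH$ the flow has a unique smooth solution for a short time. Every cscK potential has a $C^{2,\alpha}$ neighborhood from which the flow exists for all time and converges in $C^\infty$, exponentially fast, to a cscK metric.
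\end{thm}

\begin{thm}[Ko{\l}odziej \cite{Ko}]\label{notations: Ko}
If $\|e^{F_\vphi}\|_{L^2(\mu_0)}\leq A$, then $\|\vphi-\sup\vphi\|_{C^\alpha}\leq C$, where $\alpha\in(0,1)$ and $C$ depend only on $A$.
\end{thm}

\begin{thm}[Chen-He \cite{CH}]\label{notations: CH}
If $p>2n$ and $\|F_\vphi\|_{W^{1,p}(\om)}\leq A$, then $\|\vphi-\sup\vphi\|_{C^{2,\alpha}}\leq C$, where $\alpha\in(0,1)$ and $C$ depend only on $p$ and $A$.
\end{thm}

\section{Energy functionals}\label{energy}

The Monge-Amp\`ere energy $E$ is defined by $E(0)=0$ and $dE|_\vphi=\mu_\vphi$. It is increasing and concave. Aubin's functionals are
\[
I(\vphi)=\int_M\vphi\,(d\mu_0-d\mu_\vphi),\qquad J(\vphi)=\int_M\vphi\,d\mu_0-E(\vphi).
\]
For $\vphi\in\HH$ and $0\leq s\leq1$ one has (see \cite{Di,GZbook})
\begin{equation}\label{energy: facts}
0\leq J\leq I\leq(n+1)J,\qquad J(s\vphi)\leq s^{1+\frac1n}J(\vphi),\qquad\sup\vphi\leq\int_M\vphi\,d\mu_0+C.
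\end{equation}

\begin{thm}[Skoda, Zeriahi \cite{Ze}; see \cite{BBEGZ}]\label{energy: Skoda}
If $\psi\in\HH$, $\sup\psi=0$ and $J(\psi)\leq A$, then $\int_Me^{-q\psi}d\mu_0\leq C(q,A)$ for every $q>0$.
\end{thm}

We first dominate $P$ by a K\"ahler potential.

\begin{lem}\label{energy: P}
Let $\eps>0$. To each $\vphi\in\HH$ one can assign $\psi\in\HH$, continuously in the $C^\infty$ topology, such that $\psi\leq0$, $\int_M(-\psi)\,d\mu_0\leq C$ and
\begin{equation}\label{energy: P bound}
|P|+\sup\vphi-\vphi\leq C(\eps)(1+J(\vphi))-\eps\psi.
\end{equation}
If $J(\vphi)\leq A$, then $\int_Me^{-q\psi}d\mu_0\leq C(\eps,q,A)$ for all $q>0$. Moreover, if $\|e^F\|_{L^2(\mu_0)}\leq A$, then $|P|\leq C(A)$.
\end{lem}

\begin{proof}
We may assume $\sup\vphi=0$. Then $\int(-\vphi)\,d\mu_\vphi\leq C(1+J(\vphi))$ by \eqref{energy: facts}. Fix $\lambda>0$ and a sign, and put
\[
U=\pm P-(\kappa+\lambda)\vphi,\quad\beta=1+\frac{n\kappa+|\as|}{n\lambda},\quad\ell=1+\beta^{n+1}\int_M\max(U,0)\,d\mu_\vphi.
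\]
Thus $\mu_\vphi(U>\ell)\leq\beta^{-n-1}$. Choose $K=K(\lambda)$ with $K>\beta^n(1+K\beta^{-n-1})$, and a smooth $\theta:\mathbb R\to[1,K]$ equal to $1$ on $(-\infty,0]$ and to $K$ on $[1,\infty)$. Then $a=\int\theta(U-\ell)\,d\mu_\vphi$ satisfies $a\geq1$ and $\beta^na<K$. Solve
\[
\om_{\psi_\pm}^n=a^{-1}\theta(U-\ell)\,\om_\vphi^n,\qquad\sup\psi_\pm=0.
\]
At a maximum point of $U+\lambda\psi_\pm$, \eqref{notations: basic} and the arithmetic-geometric mean inequality give
\[
0\geq\tri_\vphi(U+\lambda\psi_\pm)\geq\lambda\tr_\vphi\om_{\psi_\pm}-n\lambda\beta\geq n\lambda\big[(\theta(U-\ell)/a)^{1/n}-\beta\big].
\]
So $\theta(U-\ell)<K$ at this point, and therefore $U+\lambda\psi_\pm\leq\ell+1$ on $M$. Since $P$ has mean zero, the two signs together give
\begin{equation}\label{energy: two signs}
|P|-\vphi\leq\frac{\beta^{n+1}}2\int_M|P|\,d\mu_\vphi+C(\lambda)(1+J(\vphi))-\lambda(\psi_++\psi_-).
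\end{equation}

Next let $y=\int(-\psi_\pm)\,d\mu_\vphi$. Since $\mu_{\psi_\pm}\leq K\mu_\vphi$, we have $J(\psi_\pm)\leq I(\psi_\pm)\leq Ky$. The concavity of $E$ gives $E(s\psi_\pm)\leq(I-J)(\vphi)-sy$, so by \eqref{energy: facts}
\[
sy\leq nJ(\vphi)+Cs+s^{1+\frac1n}Ky.
\]
Taking $s=(2K)^{-n}$, we get
\begin{equation}\label{energy: psi}
y+J(\psi_\pm)\leq C(\lambda)(1+J(\vphi)).
\end{equation}

Now choose $\lambda$ so large that $\beta^{n+1}\leq\frac32$, and integrate \eqref{energy: two signs} against $\mu_\vphi$. By \eqref{energy: psi} we obtain $\int|P|\,d\mu_\vphi\leq C(1+J(\vphi))$. Then \eqref{energy: two signs} with $\lambda=\eps/2$ gives \eqref{energy: P bound} for $\psi=\frac12(\psi_++\psi_-)$. The integral bounds follow from \eqref{energy: facts}, \eqref{energy: psi} and Theorem \ref{energy: Skoda}. If $e^F$ is bounded in $L^2$, then $\vphi$ and $\psi_\pm$ are bounded by Theorem \ref{notations: Ko}, and so is $P$.
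\end{proof}

In the rest of this section and in Sections \ref{volume} and \ref{long time}, $\vphi$ is a smooth solution of \eqref{notations: PCF} on $[0,T)$ with $T<\infty$ and
\begin{equation}\label{energy: initial}
|\sup\vphi_0|+J(\vphi_0)\leq A.
\end{equation}
A constant which depends on $T$ depends only on an upper bound for $T$.

\begin{prop}\label{energy: J}
For $0\leq t<T$ we have
\[
E(\vphi(t))\geq E(\vphi_0),\qquad|\sup\vphi(t)|+J(\vphi(t))\leq C(A,T).
\]
If $\phi\in\HH$ and $\phi\geq\vphi_0$, then $\int_M\max(\vphi(t)-\phi,0)\,d\mu_0\leq C(A,T,\phi)\,t$.
\end{prop}

\begin{proof}
By Jensen's inequality, $\frac d{dt}E(\vphi)=\int F\,d\mu_\vphi\geq0$. Let $\psi(t)$ be given by Lemma \ref{energy: P} with $\eps=1$, and let $\Psi(t)=\int_0^t\psi(s)\,ds$. Then
\[
\Psi\leq0,\qquad\ddb\Psi\geq-t\om,\qquad\int_M(-\Psi)\,d\mu_0\leq Ct.
\]
At a spatial maximum of $\vphi+\Psi-\phi$ we have $\om_\vphi\leq\om_\phi+t\om$. Hence at such a point
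\[
\p_t(\vphi+\Psi-\phi)=F-P+\psi\leq C(T,\phi)+C(1+J(\vphi)).
\]
It follows that
\begin{equation}\label{energy: upper}
\vphi(t)-\phi\leq-\Psi(t)+C(T,\phi)\,t+C\int_0^t(1+J(\vphi(s)))\,ds.
\end{equation}
Take for $\phi$ the constant $A$ and integrate. Since $E(\vphi(t))\geq E(\vphi_0)\geq-C(A)$, we get $J(\vphi(t))\leq C(A,T)+C\int_0^tJ(\vphi(s))\,ds$. So $J$ is bounded by Gronwall's inequality. The bound on $\sup\vphi$ follows from $E(\vphi)\leq\sup\vphi\leq\int\vphi\,d\mu_0+C$, and the last assertion follows from \eqref{energy: upper}.
\end{proof}

\section{Estimates of the volume form}\label{volume}

\begin{prop}\label{volume: main}
For $0<s\leq t<T$ we have $|\vphi|+|F|+|P|\leq C(A,s,T)$.
\end{prop}

\begin{proof}
We first bound $e^F$ in $L^2$. Let $0\leq t\leq1$ and $a=\kappa+2$. By Proposition \ref{energy: J} and Lemma \ref{energy: P} with $\eps=(1+a)^{-1}$, there is $\psi(t)$ with $(1+a)(|P|+|\vphi|)\leq C-\psi$. Put $\Psi=\int_0^t\psi$ and
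\[
Y=tF-(1+at)\vphi+\vphi_0+\Psi.
\]
Using \eqref{notations: PCF}--\eqref{notations: F}, $\tri_\vphi\vphi_0\geq-\tr_\vphi\om$ and $\tri_\vphi\Psi\geq-t\tr_\vphi\om$, we compute
\begin{align*}
(\p_t-\tri_\vphi)Y&\leq C-atF+\big[(1+at)P-a\vphi+\psi\big]+\big[\kappa t-(1+at)+1+t\big]\tr_\vphi\om\\
&\leq C-t\,(aF+ne^{-F/n})\leq C.
\end{align*}
Since $Y=0$ at $t=0$, the maximum principle gives $tF\leq C-\vphi_0-\Psi$. By the inequalities of Cauchy-Schwarz and Jensen,
\[
\int_Me^{2F}d\mu_0\leq e^{C/t}\Big(\int_Me^{-4\vphi_0/t}d\mu_0\Big)^{\frac12}\Big(\frac1t\int_0^t\!\!\int_Me^{-4\psi}d\mu_0\,dt'\Big)^{\frac12}.
\]
For fixed $t>0$ the right hand side is bounded, by Theorem \ref{energy: Skoda} and Lemma \ref{energy: P}. By Proposition \ref{energy: J} we may restart the flow at any time. Hence $e^F$ is bounded in $L^2$ on $[s/2,T)$. By Theorem \ref{notations: Ko} and Lemma \ref{energy: P}, $\vphi$ and $P$ are bounded there.

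Now move the origin of time to any point of $[s/2,T)$. For $0\leq t\leq1$,
\begin{align*}
(\p_t-\tri_\vphi)\big(tF-(\kappa+1)\vphi\big)&\leq C-\kappa F-\tr_\vphi\om\leq C,\\
(\p_t-\tri_\vphi)\big(tF+(\kappa+1)\vphi\big)&\geq-C+(\kappa+2)F+\tr_\vphi\om\geq-C,
\end{align*}
where we used $\tr_\vphi\om\geq ne^{-F/n}$ again. Therefore $t|F|\leq C$, and we take $t=\min(s/2,1)$.
\end{proof}

\section{Estimates of the linearized Monge-Amp\`ere operator}\label{linear}

There is no time variable in this section. We fix $A\geq1$ and $\vphi\in\HH$ with
\begin{equation}\label{linear: hyp}
|\vphi|+|F|+|P|\leq A.
\end{equation}

\subsection{The main proposition}
For $\tau>0$ let
\[
G_\tau=(1-\tau\tri_\vphi)^{-1}=\frac1\tau\int_0^\infty e^{-t/\tau}e^{t\tri_\vphi}\,dt.
\]
It is a Markov operator: $G_\tau u(x)$ is the integral of $u$ against a probability measure $G_\tau(x,\cdot)$. We have $\tau G_\tau\tri_\vphi u=G_\tau u-u$. Put
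\[
W=\tr_\vphi\om+|\nabla P|^2_\vphi.
\]

\begin{prop}\label{linear: main}
For every $\eps>0$ there is $\tau=\tau(A,\eps)>0$ such that $\tau G_\tau W\leq\eps$ on $M$.
\end{prop}

We shall use it through the following consequence.

\begin{cor}\label{linear: form}
For every $\eps>0$ and every smooth $u$,
\[
\int_MWu^2\,d\mu_\vphi\leq2\eps\int_M|\nabla u|_\vphi^2\,d\mu_\vphi+C(A,\eps)\int_Mu^2\,d\mu_\vphi.
\]
\end{cor}

\begin{proof}
The function $w=\tau G_\tau W$ satisfies $0\leq w\leq\eps$ and $-\tri_\vphi w=W-w/\tau$. Integration by parts and the Cauchy-Schwarz inequality give
\[
\int_M\Big(\frac W{2\eps}-\frac1\tau\Big)u^2\,d\mu_\vphi\leq\int_M\frac{-\tri_\vphi w}{w+\eps}\,u^2\,d\mu_\vphi\leq\int_M|\nabla u|^2_\vphi\,d\mu_\vphi.\qedhere
\]
\end{proof}

It is easy to bound $\tau G_\tau W$. It follows that at each point $W$ is small on average at some scale. The difficulty is to deduce that $P$ is almost constant at that scale, since we have no control on the geometry of $\om_\vphi$. For this we compare $G_\tau(x,\cdot)$ with the volume of a better metric.

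\subsection{The technical lemmas}
We call a K\"ahler metric $h$ on $M$ \emph{admissible} if $\Ric(h)\geq-h$. We write $d_h$ for its distance, $B_h(x,r)$ for its balls, $|\Sigma|_h=\int_\Sigma h^n$, and $R_h=(1-\tri_h)^{-1}$. By the Bishop-Gromov theorem there is $b=b(n)\geq1$ with $|B_h(x,r)|_h\leq e^{(b-1)r}|B_h(x,1)|_h$ for $r\geq1$. Define the probability measure
\[
m_{h,x}=Z^{-1}e^{-b\,d_h(x,\cdot)}h^n.
\]
Then $Z$ is comparable to $|B_h(x,1)|_h$, and $m_{h,x}(M\setminus B_h(x,r))\leq Ce^{-r}$, with constants depending only on $n$. No lower bound on the volume of balls is assumed anywhere.

\begin{lem}\label{linear: Ricci}
Let $h$ be admissible. The following hold, with constants depending only on $n$ and $\eps$.
\begin{enumerate}
\item For smooth $u$ with $|u|\leq1$, we have $|\nabla R_hu|\leq C$ and $R_h\big(|\ddb R_hu|^2\big)\leq C$.
\item $R_h\big(d_h(x,\cdot)\big)(x)\leq C$.
\item For every $\eps>0$ there are $r,\delta>0$ such that $R_h(x,\Sigma)\leq\eps$ for all Borel sets $\Sigma$ with $|\Sigma\cap B_h(x,r)|_h\leq\delta|B_h(x,1)|_h$.
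\item For every $\eps>0$ and every Lipschitz $u$ with $|u|\leq1$, there is $c\in[-1,1]$ with
\[
\int_M|u-c|\,dm_{h,x}\leq\eps+C(\eps)\int_M|\nabla u|_h\,dm_{h,x}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We drop the subscript $h$. Let $K_t$ be the heat kernel, so $R=\int_0^\infty e^{-t}e^{t\tri}dt$.

(1) The standard estimate $|\nabla e^{t\tri}u|\leq C(1+t^{-1/2})\sup|u|$ (see \cite{BGL}) gives the gradient bound. The Li-Yau inequality \cite{LY} for $K=K_t(x,\cdot)$ reads
\[
\frac{|\nabla K|^2}K-2\p_tK\leq C\Big(1+\frac1t\Big)K.
\]
Integrating it over $M$ and using the Cauchy-Schwarz inequality, we get $\int|\nabla K|\leq C(1+t^{-1/2})$. Hence $|R(\operatorname{div}X)|\leq C\sup|X|$ for every smooth vector field $X$. For $q=Ru$ we have $|\tri q|=|q-u|\leq2$, and Bochner's formula gives
\[
|\ddb q|^2\leq\tri|\nabla q|^2+|\nabla q|^2+2(\tri q)^2-2\operatorname{div}(\tri q\,\nabla q).
\]
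Apply $R$, and use $R\tri=R-1$ for the first term.

(2) By the Laplacian comparison theorem, $\tri\sqrt{1+d(x,\cdot)^2}\leq C$ in the sense of distributions. Apply $R$ and evaluate at $x$.

(3) By (2) we can choose $r$ with $R(x,M\setminus B(x,r))\leq\eps/3$. Choose $t_0$ so that the times outside $[t_0,1/t_0]$ contribute at most $\eps/3$ to $R(x,M)$. For $t\in[t_0,1/t_0]$, $y\in B(x,r)$ and $z\in B(x,1)$, the Harnack inequality of \cite{LY} gives $K_t(x,y)\leq C(r,t_0)K_{2t}(x,z)$. Integrating in $z$, we get $K_t(x,y)\leq C(r,t_0)/|B(x,1)|$. Now take $\delta$ small.

(4) Choose $r$ with $m_{h,x}(M\setminus B(x,r))\leq\eps/2$, and apply Buser's $L^1$ Poincar\'e inequality \cite{Bu} on $B(x,r)$.
\end{proof}

The next lemma says that the geometry at unit scale survives a bounded change of the potential.

\begin{lem}\label{linear: path}
Let $h_\lambda$, $0\leq\lambda\leq1$, be a smooth family of admissible metrics with
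\[
\p_\lambda h_\lambda=\ddb R_{h_\lambda}\xi,
\]
where $\xi$ is a smooth function with $|\xi|\leq L$. For every $\eps>0$ there is $\delta=\delta(n,L,\eps)>0$ such that $m_{h_0,x}(\Sigma)\leq\delta$ implies $R_{h_\lambda}(x,\Sigma)\leq\eps$ for all $\lambda$.
\end{lem}

\begin{proof}
We write $R_\lambda$, $d_\lambda$, $B_\lambda$ for the objects attached to $h_\lambda$. Since $\p_\lambda\log h_\lambda^n=R_\lambda\xi-\xi$, any two of the volume forms have ratio at most $e^{2L}$.

Let $u$ be smooth with $|u|\leq1$. Differentiating $(1-\tri_{h_\lambda})R_\lambda u=u$, we get
\[
\p_\lambda R_\lambda u=-R_\lambda\langle\ddb R_\lambda\xi,\ddb R_\lambda u\rangle.
\]
By the Cauchy-Schwarz inequality and Lemma \ref{linear: Ricci}(1), $|\p_\lambda R_\lambda u|\leq CL$. We combine this with the gradient bound in the same lemma. There is $c=c(n)>0$ such that, if $d_\lambda(x,y)\leq c$ and $L|\lambda-\lambda'|\leq c$, then
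\[
|R_{\lambda'}u(x)-R_{\lambda'}u(y)|\leq\tfrac12.
\]
By approximation this holds for all continuous $u$ with $|u|\leq1$.

Let $D=d_{\lambda'}(x,y)>0$ and take $u=\min(1,d_{\lambda'}(x,\cdot)/D)$. Then $u\geq1-d_{\lambda'}(y,\cdot)/D$. Lemma \ref{linear: Ricci}(2) gives $R_{\lambda'}u(x)\leq C/D$ and $R_{\lambda'}u(y)\geq1-C/D$. Hence $D\leq4C$. Cutting an $h_\lambda$-geodesic into pieces of length at most $c$, we obtain $d_{\lambda'}\leq C(d_\lambda+1)$ whenever $L|\lambda-\lambda'|\leq c$. After at most $1+L/c$ such steps,
\[
d_{\lambda'}\leq C(L)(d_\lambda+1)\qquad\text{for all }\lambda,\lambda'\in[0,1].
\]
Thus $B_\lambda(x,r)\subset B_0(x,r')$ with $r'=r'(L,r)$. Also $B_0(x,1)\subset B_\lambda(x,C(L))$, so $|B_0(x,1)|_{h_0}\leq C(L)|B_\lambda(x,1)|_{h_\lambda}$ by the Bishop-Gromov theorem. Therefore
\[
|\Sigma\cap B_\lambda(x,r)|_{h_\lambda}\leq C(L,r)\,m_{h_0,x}(\Sigma)\,|B_\lambda(x,1)|_{h_\lambda},
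\]
and Lemma \ref{linear: Ricci}(3) applies.
\end{proof}

We also need a weighted form of the integration by parts in Yau's $C^0$ estimate \cite{Yau}.

\begin{lem}\label{linear: mixed}
Let $h$ and $h'=h-\ddb v$ be K\"ahler metrics, let $p\geq b^2$, and let $\Theta=e^{pv-b\,d_h(x,\cdot)}$. Then for $0\leq j\leq n$,
\[
\int_M\Theta\,(h')^j\wedge h^{n-j}\leq2^n\int_M\Theta\,(h')^n.
\]
\end{lem}

\begin{proof}
Denote the left hand side by $M_j$. Let $\rho=d_h(x,\cdot)$, and for $j<n$ let $\Omega=(h')^j\wedge h^{n-1-j}$. Since $\sqrt{-1}\,\p\rho\wedge\bar\p\rho\leq h$ almost everywhere,
\begin{align*}
M_{j+1}-M_j&=\mathrm{Re}\int_M\Theta\,\sqrt{-1}\,(p\,\p v-b\,\p\rho)\wedge\bar\p v\wedge\Omega\\
&\geq-\frac{b^2}{4p}\int_M\Theta\,\sqrt{-1}\,\p\rho\wedge\bar\p\rho\wedge\Omega\geq-\frac14M_j.
\end{align*}
So $M_j\leq2M_{j+1}$.
\end{proof}

\subsection{Regularization at a given scale}
For $0<\sigma\leq1/\kappa$ and $\chi\in\HH$, let $\psi=\TT_\sigma\chi\in\HH$ be the solution of
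\begin{equation}\label{linear: reg}
F_\psi=\frac{\psi-\chi}\sigma+\kappa\chi.
\end{equation}
The metric $\sigma^{-1}\om_\psi$ is admissible, because
\[
\Ric(\om_\psi)+\sigma^{-1}\om_\psi=\Ric(\om)+\kappa\om+(\sigma^{-1}-\kappa)\,\om_\chi\geq0.
\]
The maximum principle applied to $\psi-\chi$ gives
\begin{equation}\label{linear: reg C0}
|\TT_\sigma\chi-\chi|\leq\sigma\sup|F_\chi-\kappa\chi|.
\end{equation}

Given $\sigma$ and $x\in M$, we set
\begin{equation}\label{linear: gh}
g=\sigma^{-1}\om_\vphi,\qquad h=\sigma^{-1}\om_{\TT_\sigma\vphi},\qquad m=m_{h,x}.
\end{equation}
By \eqref{linear: hyp}, \eqref{linear: reg} and \eqref{linear: reg C0},
\begin{equation}\label{linear: compare}
|\TT_\sigma\vphi-\vphi|\leq\kappa A\sigma,\qquad e^{-2\kappa A}h^n\leq g^n\leq e^{2\kappa A}h^n.
\end{equation}
So Lemma \ref{linear: mixed}, with $h'=g$, $p=b^2$ and $j=1,n-1$, yields
\begin{equation}\label{linear: traces}
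\int_M(\tr_hg+\tr_gh)\,dm\leq C(A).
\end{equation}

We now show that $G_\tau(x,\cdot)$ is absolutely continuous with respect to $m$, uniformly in the scale.

\begin{lem}\label{linear: abs cont}
There is $C_1=C_1(A)$, and for every $N\geq1$ there is $\delta=\delta(A,N)\in(0,1)$, with the following property. Let $0<\tau\leq1/\kappa$ and $x\in M$, and define $m$ by \eqref{linear: gh} with $\sigma=\tau/N$. If $u:M\to[0,1]$ is a Borel function with $\int u\,dm\leq\delta$, then $G_\tau u(x)\leq C_1/N$.
\end{lem}

\begin{proof}
By approximation in $L^1(m+G_\tau(x,\cdot))$, and after halving $\delta$, it is enough to treat smooth $u$. Let $\chi=\vphi+\eta\in\HH$ solve
\[
\om_\chi^n=e^{\eta/\tau+Nu}\,\om_\vphi^n.
\]
The maximum principle gives $-N\tau\leq\eta\leq0$. By the concavity of $\log\det$ we have $\eta/\tau+Nu\leq\tri_\vphi\eta$, and so $\eta\leq-N\tau G_\tau u$. It remains to prove that $\eta(x)\geq-C_1\tau$.

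\emph{Step 1: a lower bound in measure.} Let $v=(\TT_\sigma\vphi-\chi)/\sigma$ and $h'=\sigma^{-1}\om_\chi=h-\ddb v$. By \eqref{linear: compare},
\[
|v+N\eta/\tau|\leq\kappa A,\qquad(h')^n\leq e^{2\kappa A+\eta/\tau+Nu}h^n.
\]
Choose $C_2=C_2(A)$ with $2^ne^{2\kappa A+1-C_2}\leq\frac12$. Where $\eta\leq-C_2\tau$ and $u\leq1/N$, we have $2^n(h')^n\leq\frac12h^n$. Everywhere we have $(h')^n\leq C(A,N)h^n$ and $v\leq N^2+\kappa A$. Where $\eta>-C_2\tau$, we have $v\leq C_2N+\kappa A$. Finally $m(u>1/N)\leq N\delta$. Hence Lemma \ref{linear: mixed} with $j=0$ gives, for all $p\geq b^2$,
\[
\int_Me^{pv}dm\leq\frac12\int_Me^{pv}dm+C(A,N)\big(e^{p(C_2N+\kappa A)}+\delta\,e^{p(N^2+\kappa A)}\big).
\]
Put $C_3=C_2+2\kappa A+1$ and $\Sigma=\{\eta<-C_3\tau\}$. On $\Sigma$ we have $v\geq C_2N+\kappa A+1$. Therefore
\begin{equation}\label{linear: Sigma}
m(\Sigma)\leq C(A,N)\big(e^{-p}+\delta\,e^{pN^2}\big).
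\end{equation}
This is as small as we wish if we choose first $p$ and then $\delta$.

\emph{Step 2: a lower bound at $x$.} Let $\psi_\lambda=\TT_\sigma(\vphi+\lambda\eta)$ and $h_\lambda=\sigma^{-1}\om_{\psi_\lambda}$ for $0\leq\lambda\leq1$. These metrics are admissible and $h_0=h$. Differentiating \eqref{linear: reg}, we find
\[
\p_\lambda\psi_\lambda=(1-\kappa\sigma)R_{h_\lambda}\eta.
\]
So Lemma \ref{linear: path} applies with $\xi=(1-\kappa\sigma)\eta/\sigma$ and $L=N^2$. By \eqref{linear: Sigma} we can fix $\delta=\delta(A,N)$ so that $R_{h_\lambda}(x,\Sigma)\leq1/N$ for all $\lambda$. Since $\eta\geq-N\tau$, it follows that $R_{h_\lambda}\eta(x)\geq-(C_3+1)\tau$. Hence
\[
\psi_1(x)-\psi_0(x)\geq-(C_3+1)\tau.
\]
Moreover $|F_\chi-\kappa\chi|\leq\kappa A+2N$. As $\sigma=\tau/N$, \eqref{linear: reg C0} gives $|\psi_1-\chi|\leq(\kappa A+2)\tau$ and $|\psi_0-\vphi|\leq\kappa A\tau$. Thus $\eta(x)\geq-C_1\tau$ with $C_1=C_3+2\kappa A+3$.
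\end{proof}

To isolate a single scale we use the operator
\[
H_\tau=\frac1\tau\int_\tau^\infty e^{-t/\tau}e^{t\tri_\vphi}\,dt.
\]
The measure $H_\tau(x,\cdot)$ has mass $1/e$ and is at most $G_\tau(x,\cdot)$. The following lemma is a weak Poincar\'e inequality for $\om_\vphi$.

\begin{lem}\label{linear: Poincare}
For every $\eps>0$ there is $\delta'=\delta'(A,\eps)>0$ with the following property. If $0<\tau\leq1/\kappa$, and $u$ is a smooth function with $|u|\leq1$ and $\tau H_\tau(|\nabla u|_\vphi^2)(x)\leq\delta'$, then $G_\tau(|u-c|)(x)\leq\eps$ for some $c\in[-1,1]$.
\end{lem}

\begin{proof}
Fix $N\geq1$ with $C_1/N\leq\min(\frac\eps2,\frac1{10})$, and let $\delta$, $\sigma$, $g$, $h$, $m$ be as in Lemma \ref{linear: abs cont}. In this proof constants depend on $A$ and $\eps$. Let $Z$ be the normalizing constant of $m$, and write $H_\tau(x,\cdot)=Z^{-1}k\,g^n$. The function $k$ is smooth and positive. Integration by parts in $t$ gives $\tau\tri_\vphi k\leq k$, and hence
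\[
\tri_g\log k+|\nabla\log k|_g^2\leq1.
\]
As in Moser's logarithmic lemma \cite{Mo}, we integrate this against $e^{-b\rho}g^n$, where $\rho=d_h(x,\cdot)$. Since $|\nabla\rho|_g^2\leq\tr_gh$, \eqref{linear: compare} and \eqref{linear: traces} give
\begin{equation}\label{linear: log}
\int_M|\nabla\log k|_g^2\,dm\leq C\int_M(1+\tr_gh)\,dm\leq C.
\end{equation}

We claim that there is a constant $k_0>0$ with
\begin{equation}\label{linear: k0}
m(k\geq k_0)>\delta.
\end{equation}
Choose $r$ with $m(M\setminus B_h(x,r))\leq\delta$. By Lemma \ref{linear: abs cont}, $H_\tau(x,\cdot)$ gives mass at most $\frac1{10}$ to $M\setminus B_h(x,r)$. It gives mass at most $k_0Z^{-1}\int_{B_h(x,r)}g^n\leq Ck_0$ to $B_h(x,r)\cap\{k<k_0\}$, and we choose $k_0$ with $Ck_0\leq\frac1{10}$. Since $\frac1e>\frac3{10}$, we get $G_\tau(x,\{k\geq k_0\})>\frac1{10}$. Now \eqref{linear: k0} follows from Lemma \ref{linear: abs cont}.

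For $\ell>0$ let
\[
\zeta=\min\big(1,\max\big(0,1+\ell^{-1}\log(k/k_0)\big)\big).
\]
Thus $\zeta=1$ where $k\geq k_0$, and $\zeta=0$ where $k\leq k_0e^{-\ell}$. By \eqref{linear: log} and the hypothesis on $u$,
\[
\int_M|\nabla\zeta|_g^2\,dm\leq C\ell^{-2},\qquad\int_M\zeta^2|\nabla u|_g^2\,dm\leq Ce^\ell\,\sigma H_\tau(|\nabla u|_\vphi^2)(x)\leq Ce^\ell\delta'.
\]
Every Lipschitz function $w$ satisfies $|\nabla w|_h^2\leq|\nabla w|_g^2\tr_hg$. So the Cauchy-Schwarz inequality and \eqref{linear: traces} yield
\[
\int_M\big(|\nabla\zeta|_h+|\nabla(\zeta u)|_h\big)\,dm\leq C\ell^{-1}+C(e^\ell\delta')^{\frac12}.
\]
Choose $\ell$ large and then $\delta'$ small. By Lemma \ref{linear: Ricci}(4) there are $c_0,c\in[-1,1]$ with
\[
\int_M|\zeta-c_0|\,dm\leq\frac{\delta^2}4,\qquad\int_M|\zeta u-c|\,dm\leq\frac{\delta^2}4.
\]
The first inequality and \eqref{linear: k0} give $|1-c_0|\leq\delta/4$, so $\int(1-\zeta)\,dm\leq\delta/2$. Hence $\int|u-c|\,dm\leq\delta$. Lemma \ref{linear: abs cont} applied to $\frac12|u-c|$ finishes the proof.
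\end{proof}

\subsection{Proof of the main proposition}
In this subsection $C$ depends only on $A$. The function
\[
w_\tau=\tau G_\tau W=\int_0^\infty e^{-t/\tau}e^{t\tri_\vphi}W\,dt
\]
increases with $\tau$. By \eqref{notations: basic},
\[
\tau G_\tau(\tr_\vphi\om)=n\tau+\vphi-G_\tau\vphi.
\]
Also $2|\nabla P|_\vphi^2=\tri_\vphi(P-c)^2-2(P-c)\tri_\vphi P$. Applying $\tau G_\tau$ to this identity, we obtain for every $c\in[-A,A]$
\begin{equation}\label{linear: w}
w_\tau\leq C\big(\tau+|\vphi-G_\tau\vphi|+G_\tau|P-c|\big).
\end{equation}
In particular $w_\tau\leq C$ for $\tau\leq1$.

Let $0<\eps<1$, $\tau_0=\eps/\kappa$ and $x\in M$. Fix a smooth embedding $\iota:M\to[-1,1]^l$ which depends only on $M$. Its components satisfy $|\nabla\iota_j|_\vphi^2\leq C\tr_\vphi\om$. Since $\int_0^{\min(t,\tau_0)}e^{-t/\tau}\frac{d\tau}\tau\leq e^{-t/\tau_0}$, Fubini's theorem gives
\[
\int_0^{\tau_0}\tau H_\tau W(x)\,\frac{d\tau}\tau\leq w_{\tau_0}(x)\leq C.
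\]
So there is $\tau_1=\tau_1(A,\eps)>0$, independent of $x$, such that for some $\tau\in[\tau_1,\tau_0]$ the hypothesis of Lemma \ref{linear: Poincare} holds at $x$ for $P/A$ and for all the $\iota_j$. We obtain $c\in[-A,A]$ and $a\in\mathbb R^l$ with
\begin{equation}\label{linear: P const}
G_\tau(|P-c|)(x)+G_\tau(|\iota-a|)(x)\leq C\eps.
\end{equation}
Let $z\in M$ minimize $|\iota-a|$. Then $d_\om(z,\cdot)\leq C|\iota-\iota(z)|\leq2C|\iota-a|$, so
\[
G_\tau(d_\om(z,\cdot))(x)\leq C\eps.
\]

We claim that $z$ is close to $x$. Take holomorphic coordinates $y$ centered at $z$ on a ball of uniform size, and multiply $\frac12\log(|y|^2+\eps^2)$ by a fixed cutoff function. This gives a smooth function $\gamma$ on $M$ with
\[
\ddb\gamma\geq-C\om,\qquad|\gamma-\log(d_\om(z,\cdot)+\eps)|\leq C.
\]
By Jensen's inequality,
\[
\gamma(x)=G_\tau\gamma(x)-\tau G_\tau\tri_\vphi\gamma(x)\leq G_\tau\gamma(x)+Cw_\tau(x)\leq\log\eps+C.
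\]
Hence $d_\om(z,x)\leq C\eps$, and so $G_\tau(d_\om(x,\cdot))(x)\leq C\eps$. By Theorem \ref{notations: Ko} and Jensen's inequality, $|\vphi-G_\tau\vphi|(x)\leq C\eps^\alpha$. Now \eqref{linear: w} and \eqref{linear: P const} give
\[
w_{\tau_1}(x)\leq w_\tau(x)\leq C\eps^\alpha.
\]
Since $x$ and $\eps$ are arbitrary, Proposition \ref{linear: main} follows.\qed

\section{Long time existence of the pseudo-Calabi flow}\label{long time}

\begin{thm}\label{long time: main}
Let $\vphi$ be a smooth solution of \eqref{notations: PCF} on $[0,T)$, $T<\infty$, which satisfies \eqref{energy: initial}. For every $k$ and $s>0$ there is $C=C(A,k,s,T)$ such that
\[
\om_{\vphi(t)}\geq C^{-1}\om,\qquad\|\vphi(t)\|_{C^k(M,\om)}\leq C\qquad\text{for }s\leq t<T.
\]
\end{thm}

By the equation and elliptic regularity for $P$, the same then holds for all time derivatives of $\vphi$.

\begin{proof}[Proof of Theorem \ref{intro: long time}]
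Suppose that the maximal existence time $T$ is finite. By Theorem \ref{long time: main}, $\vphi$ extends smoothly to $M\times[0,T]$ and $\vphi(T)\in\HH$. By Theorem \ref{notations: CZ} the flow continues from $\vphi(T)$, which is a contradiction.
\end{proof}

Theorem \ref{long time: main} rests on the following integral estimate. In this section all derivatives and norms are those of $\om_\vphi$ unless indicated, and
\[
Q=\tr_\vphi\om+|\nabla F|^2.
\]

\begin{lem}\label{long time: Q}
For every $p\geq1$ and $0<s\leq t<T$ we have $\int_MQ^p\,d\mu_\vphi\leq C(A,p,s,T)$.
\end{lem}

\begin{proof}
By Proposition \ref{volume: main}, \eqref{linear: hyp} holds on $[s/2,T)$ with some constant $A_1$ in place of $A$. We work on this interval, and we may assume $p\geq1+4A_1^2$. Put $v=\tr_\vphi\om$. It is bounded below, so $|\tri P|\leq Cv$.

Let $\Gamma$ be the difference of the connections of $\om_\vphi$ and $\om$. Let $|\Gamma|_*$ be its norm when the upper index is measured by $\om$ and the lower ones by $\om_\vphi$. Set
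\[
\beta=\om+\sqrt{-1}\,\p F\wedge\bar\p F,\qquad\mathcal G=|\Gamma|_*^2+|\nabla\nabla F|^2+|\nabla\bar\nabla F|^2,
\]
so that $Q=\tr_\vphi\beta$. In a frame which is unitary for $\om_\vphi$ and diagonalizes $\om$, one sees that $|\nabla\om|^2\leq Cv|\Gamma|_*^2$. Hence
\begin{equation}\label{long time: gradient}
|\nabla Q|^2+|\nabla\beta|^2\leq CQ\mathcal G.
\end{equation}
Along the flow,
\[
\p_t\om_\vphi+\Ric(\om_\vphi)=\Ric(\om)-\ddb P.
\]
So the Chern-Lu formula \cite{Lu} for $v$, Bochner's formula for $|\nabla F|^2$ and \eqref{notations: F} give
\begin{equation}\label{long time: evolution}
(\p_t-\tri)Q\leq-\mathcal G+\langle\ddb P,\beta\rangle-2\langle\nabla\tri P,\nabla F\rangle+CvQ.
\end{equation}

Let $U=Q^p$ and $d\tilde\mu=e^{(F^2-F)/2}d\mu_\vphi$, and let $Y=\int U\,d\tilde\mu$. We have $\p_t\,d\tilde\mu=(F+\frac12)(\tri F-\tri P)\,d\tilde\mu$. Integrating by parts the terms with $\tri U$ and $\tri F$, we obtain
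\begin{align*}
Y'={}&\int_M\Big[pQ^{p-1}(\p_t-\tri)Q-\big(F+\tfrac12\big)U\tri P\Big]d\tilde\mu\\
&-\int_M\Big[\frac{p-1}p\frac{|\nabla U|^2}U+2F\langle\nabla F,\nabla U\rangle+\big(F^2+\tfrac34\big)U|\nabla F|^2\Big]d\tilde\mu.
\end{align*}
The second bracket is at least
\[
\Big(\frac34-\frac{F^2}{p-1}\Big)U|\nabla F|^2\geq\frac12U|\nabla F|^2.
\]
In the two terms of \eqref{long time: evolution} which contain $P$ we integrate by parts once. By \eqref{long time: gradient},
\begin{align*}
\Big|\int_MQ^{p-1}\langle\ddb P,\beta\rangle\,d\tilde\mu\Big|&\leq C\int_M|\nabla P|\big(Q^{p-\frac12}\mathcal G^{\frac12}+Q^p|\nabla F|\big)\,d\tilde\mu,\\
\Big|\int_MQ^{p-1}\langle\nabla\tri P,\nabla F\rangle\,d\tilde\mu\Big|&\leq C\int_Mv\big(Q^{p-1}\mathcal G^{\frac12}+Q^p\big)\,d\tilde\mu.
\end{align*}
Now use Young's inequality, $v\leq Q$ and $Q^{p+1}=vQ^p+Q^p|\nabla F|^2$. Since $\tilde\mu$ and $\mu_\vphi$ are comparable, there is $c>0$ with
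\[
Y'\leq-c\int_M\big(Q^{p-1}\mathcal G+Q^{p+1}\big)\,d\mu_\vphi+C\int_MWQ^p\,d\mu_\vphi.
\]
Apply Corollary \ref{linear: form} to $u=Q^{p/2}$, for which $|\nabla u|^2\leq CQ^{p-1}\mathcal G$. For $\eps$ small the gradient term is absorbed, and H\"older's inequality gives
\[
Y'\leq-c'Y^{1+\frac1p}+C
\]
with $c'>0$. Hence $Y(t)\leq C\big(1+(t-s/2)^{-p}\big)$, whatever the value of $Y(s/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{long time: main}]
We have $\tr_\om\om_\vphi\leq Ce^F(\tr_\vphi\om)^{n-1}$, and so $|\nabla F|_\om^2\leq CQ^n$. By Lemma \ref{long time: Q}, $F$ is bounded in $W^{1,p}(\om)$ for every $p$, at times bounded away from $0$. Theorem \ref{notations: CH} then bounds $\vphi$ in $C^{2,\alpha}$. Since $F$ is bounded, $\om_\vphi\geq C^{-1}\om$.

Suppose that $\vphi(t)$ is bounded in $C^{k,\alpha}(M)$ for some $k\geq2$ and $\alpha>0$. Since $\p_t\vphi=F-P$ is bounded, interpolation shows that the space derivatives of $\vphi$ of order at most $k$ are uniformly H\"older continuous in space and time. We apply the interior parabolic Schauder estimates to
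\[
(\p_t-\tri_\vphi)F=\as-\tr_\vphi\Ric(\om).
\]
They bound $F(t)$ in $C^{k,\alpha'}(M)$ for some $\alpha'>0$, after an arbitrarily short waiting time. The elliptic Schauder estimates for the differentiated equation $\om_\vphi^n=e^F\om^n$ then bound $\vphi(t)$ in $C^{k+2,\alpha'}(M)$. The theorem follows by induction.
\end{proof}

\section{Pseudo-Calabi flow in the space of K\"ahler metrics}\label{space}

\subsection{Convergence to a cscK metric}
Let $\nu$ be the $K$-energy. Along the flow one has \cite{CZ}
\begin{equation}\label{space: K energy}
\frac d{dt}\nu(\vphi)=-D(\om_\vphi),\qquad D(\om_\vphi)=\int_M|\nabla f(\vphi)|_\vphi^2\,d\mu_\vphi.
\end{equation}
We regard $J$ as a function of the metric. We say that $\nu$ is \emph{proper modulo automorphisms} if it is bounded below and $\inf_{\varrho\in\Aut_0(M)}J(\varrho^*\om_\vphi)$ is bounded on each sublevel set of $\nu$.

\begin{thm}[Berman-Darvas-Lu {\cite[Theorem 1.5]{BDL}}]\label{space: BDL}
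If the class contains a cscK metric, there are $c,C>0$ such that
\[
\nu(\vphi)\geq c\inf_{\varrho\in\Aut_0(M)}J(\varrho^*\om_\vphi)-C\qquad\text{for all }\vphi\in\HH.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{intro: convergence}]
By Theorem \ref{space: BDL} we may assume that $\nu$ is proper modulo automorphisms. The flow exists for all time by Theorem \ref{intro: long time}. By \eqref{space: K energy} there are $t_j\to\infty$ with $D(\om_{\vphi(t_j)})\to0$. Since $\nu$ decreases, there are $\varrho_j\in\Aut_0(M)$ with $J(\varrho_j^*\om_{\vphi(t_j-1)})\leq C$.

The metrics $\varrho_j^*\om_{\vphi(t_j-1+t)}$, $t\geq0$, solve the pseudo-Calabi flow in the same class. We normalize their initial potentials to have supremum $0$ and apply Theorem \ref{long time: main} at $t=1$. A subsequence of $\varrho_j^*\om_{\vphi(t_j)}$ converges smoothly to a K\"ahler metric $\om_\infty$. As $D$ is invariant under automorphisms, $D(\om_\infty)=0$. So $\om_\infty$ is a cscK metric.

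Fix one $j$ such that $\varrho_j^*\om_{\vphi(t_j)}$ lies in the neighborhood of $\om_\infty$ given by Theorem \ref{notations: CZ}. Then $\varrho_j^*\om_{\vphi(t)}$ converges exponentially to a cscK metric as $t\to\infty$. Since $\varrho_j$ is fixed, so does $\om_{\vphi(t)}$.
\end{proof}

\subsection{Initial data of finite energy}
The functional $E$ extends to all $\om$-plurisubharmonic functions. It is continuous along decreasing sequences and upper semicontinuous for $L^1$ convergence, and $\mathcal E^1=\{E>-\infty\}$; see \cite{GZbook}. By Darvas \cite{Da}, $(\mathcal E^1,d_1)$ is a metric space in which convergence means $L^1$ convergence together with convergence of $E$. Moreover $d_1(\phi,\phi')=E(\phi)-E(\phi')$ if $\phi\geq\phi'$.

\begin{proof}[Proof of Theorem \ref{intro: weak}]
Choose $\phi_j\in\HH$ decreasing to $\vphi_0$ \cite{BK}. They satisfy \eqref{energy: initial} with a common constant. By Theorems \ref{intro: long time} and \ref{long time: main}, a subsequence of the flows from $\phi_j$ converges smoothly on compact subsets of $M\times(0,\infty)$ to a solution $\vphi$. We pass to the limit in Proposition \ref{energy: J}. For $0<t\leq1$ and every $i$,
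\[
|\sup\vphi(t)|\leq C,\qquad E(\vphi(t))\geq E(\vphi_0),\qquad\int_M\max(\vphi(t)-\phi_i,0)\,d\mu_0\leq C_it.
\]
So the family $\vphi(t)$ is relatively compact in $L^1$. Let $\vphi_*$ be its limit along a sequence $t_j\to0$. Then $\vphi_*\leq\phi_i$ for all $i$, so $\vphi_*\leq\vphi_0$. Hence
\[
E(\vphi_0)\leq\liminf E(\vphi(t_j))\leq\limsup E(\vphi(t_j))\leq E(\vphi_*)\leq E(\vphi_0).
\]
It follows that $\vphi_*=\vphi_0$ and $E(\vphi(t_j))\to E(\vphi_0)$. This proves $d_1(\vphi(t),\vphi_0)\to0$.

Now let $\vphi_0\in C^{1,1}$, so that its Monge-Amp\`ere density is bounded. Approximate this density in $L^1$ by smooth, positive, uniformly bounded densities, and let $\phi_j$ solve the corresponding Monge-Amp\`ere equations. Suitably normalized, the $\phi_j$ converge uniformly to $\vphi_0$, by Ko{\l}odziej's stability theorem \cite{Ko03}. After adding small constants and passing to a subsequence, they decrease. Consider the flow from $\phi_j$, with $a$ and $\Psi$ as in the proof of Proposition \ref{volume: main}. For $t\leq1$,
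\[
(\p_t-\tri_\vphi)(F-a\vphi+\Psi)\leq C-aF-\tr_\vphi\om\leq C.
\]
The initial value is bounded above independently of $j$. So $F\leq C-\Psi$, and $e^F$ is bounded in $L^2$ uniformly in $j$ and $t\in[0,1]$. By Theorem \ref{notations: Ko} the limit $\vphi(t)$ is bounded in $C^\alpha(M)$ for $t\leq1$. Therefore its convergence to $\vphi_0$ is uniform.
\end{proof}

\section{Further remarks and problems}

Donaldson \cite{Do} proved that a $K$-stable polarized toric surface with zero Futaki invariant admits a cscK metric. So Theorem \ref{intro: convergence} also answers Question 8.7 of \cite{CZ}. The initial metric need not be torus invariant, and no automorphisms are needed for the convergence.

Theorem \ref{intro: weak} is an existence statement. The flow has no evident comparison principle, and we have not proved uniqueness for nonsmooth initial data.

\begin{ques}
Is the solution in Theorem \ref{intro: weak} uniquely determined by $\vphi_0$?
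\end{ques}

Proposition \ref{linear: main} is weaker than a complex version of the theorem of Caffarelli-Guti\'errez, and we make no claim about the rate at which $\tau G_\tau W$ tends to zero.

\begin{ques}
Does a two-sided bound on $F$ imply a H\"older estimate for $P$ with respect to the background metric?
\end{ques}

Finally, by Theorem \ref{intro: convergence} the flow converges to a cscK metric exactly when the class contains one. We do not describe its behavior otherwise.

\begin{ques}
In a class without cscK metrics, does the pseudo-Calabi flow single out a canonical destabilizing degeneration as $t\to\infty$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{Au} T. Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

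\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020); arXiv:1602.03114.

\bibitem{BK} Z. B{\l}ocki and S. Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).

\bibitem{CG} L. Caffarelli and C. Guti\'errez, \emph{Properties of the solutions of the linearized Monge-Amp\`ere equation}, Amer. J. Math. 119 (1997).

\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).

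\bibitem{CC} X. X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).

\bibitem{CH} X. X. Chen and W. He, \emph{The complex Monge-Amp\`ere equation on compact K\"ahler manifolds}, Math. Ann. 354 (2012); arXiv:1004.0543.

\bibitem{CZ} X. X. Chen and K. Zheng, \emph{The pseudo-Calabi flow}, J. Reine Angew. Math. 674 (2013); arXiv:1004.2663.

\bibitem{CT} J. Cheng and J. Tian, \emph{An improvement of regularity result for pseudo Calabi flow}, arXiv:2603.19405.

\bibitem{Da} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).

\bibitem{Di} W. Y. Ding, \emph{Remarks on the existence problem of positive K\"ahler-Einstein metrics}, Math. Ann. 282 (1988).

\bibitem{Do} S. K. Donaldson, \emph{Constant scalar curvature metrics on toric surfaces}, Geom. Funct. Anal. 19 (2009).

\bibitem{GZbook} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

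\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).

\bibitem{GPS} B. Guo, D. H. Phong and J. Sturm, \emph{Green's functions and complex Monge-Amp\`ere equations}, J. Differential Geom. 127 (2024).

\bibitem{GPT} B. Guo, D. H. Phong and F. Tong, \emph{On $L^\infty$ estimates for complex Monge-Amp\`ere equations}, Ann. of Math. 198 (2023).

\bibitem{Ko03} S. Ko{\l}odziej, \emph{The Monge-Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003).

\bibitem{Ko} S. Ko{\l}odziej, \emph{H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds}, Math. Ann. 342 (2008).

\bibitem{LT} G. La Nave and G. Tian, \emph{A continuity method to construct canonical metrics}, Math. Ann. 365 (2016).

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

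\bibitem{Lu} Y.-C. Lu, \emph{Holomorphic mappings of complex manifolds}, J. Differential Geom. 2 (1968).

\bibitem{Mo} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961).

\bibitem{OA} OpenAI, \emph{A finite-time singularity of Calabi flow on projective space}, preprint, September 2026, github.com/openai/math.

\bibitem{Ru} Y. A. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).

\bibitem{ST} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).

\bibitem{TZ} J. Tian and K. Zheng, \emph{Pseudo-Calabi flow on toric variety}, arXiv:2610.34340.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

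\bibitem{Ze} A. Zeriahi, \emph{Volume and capacity of sublevel sets of a Lelong class of plurisubharmonic functions}, Indiana Univ. Math. J. 50 (2001).

\bibitem{Zh} K. Zhang, \emph{The Ricci iteration towards cscK metrics}, arXiv:2311.15524.

\end{thebibliography}
\end{document}
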